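\documentclass[10pt]{amsart}
\usepackage{amssymb}

\renewcommand{\d}{\mathrm{d}}
\newcommand{\bbR}{{\mathbb R}}
\newcommand{\bbE}{{\mathbb E}}
\newcommand{\bbZ}{{\mathbb Z}}
\newcommand{\xb}{\mathbf{x}}
\newcommand{\eb}{\mathbf{e}}
\newcommand{\nb}{\mathbf{n}}
\newcommand{\ep}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cW}{\mathcal W}
\newcommand{\sK}{\mathsf K}
\newcommand{\sE}{\mathsf E}
\DeclareMathOperator{\cn}{cn}
\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\dn}{dn}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}

\begin{document}

\title[Closed elliptic Weingarten surfaces]
      {Hopf's Problem\\ for elliptic\\ Weingarten Surfaces}
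\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We determine which elliptic Weingarten relations $H=f(H^2{-}K)$ are
satisfied by a closed immersed surface in Euclidean space other than a
round sphere. They are exactly the relations satisfied by a circular
cylinder, and each of them is satisfied by infinitely many tori.

Some of these relations admit no closed surface of genus greater than
one. If the relation is uniformly elliptic and obeys scale-invariant
bounds on two further derivatives, then every sufficiently large genus
occurs. The relation is never assumed to be close to that of constant
mean curvature.
\end{abstract}

\maketitle

\setcounter{section}{-1}

\section{Introduction}\label{sec: intro}

A closed surface of constant mean curvature in~$\bbE^3$ is a round
sphere if it has genus zero (Hopf~\cite{Hopf}) or if it is embedded
(Alexandrov~\cite{Alex}). Hopf asked whether there are any others.
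Wente~\cite{Wente} found immersed tori, and Kapouleas~\cite{Kap1,Kap2}
found examples of every higher genus. For constant Gaussian curvature
the answer is the opposite one: by Liebmann's Theorem, there are only
spheres.

Both conditions belong to the family of Weingarten relations
\be\label{eq: W}
H=f(H^2-K),
\ee
where $f$ is smooth on an open interval containing~$[0,\infty)$. The
relation is \emph{elliptic} if $4xf'(x)^2<1$ for all~$x\ge0$. The
theorems of Hopf and Alexandrov hold for all elliptic relations, and much
of the theory of constant mean curvature has since been carried over
to them (see \cite{RS,ST,AEG,FGM}). Bryant~\cite{Bryant} attached a
holomorphic quadratic differential to every solution of~\eqref{eq: W}.
He deduced that any torus satisfying~\eqref{eq: W} is free of umbilics,
and that every closed solution is round if $f(x)^2\ge x$ for
all~$x\ge0$. Much less is known about existence. To our knowledge, the
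only non-round closed solutions of elliptic relations in the literature
are surfaces of constant mean curvature and their parallel surfaces.

The purpose of this paper is to answer Hopf's question for every
elliptic relation. Bryant's obstruction turns out to be the only one:
\emph{an elliptic relation has a non-round closed solution if and only
if it is satisfied by a circular cylinder, and then it is satisfied by
infinitely many immersed tori} (Theorem~\ref{thm: main}). The
construction uses only the germ of the relation at the cylinder
(Theorem~\ref{thm: tori}).

In this generality one cannot ask for more than tori, since there are
elliptic relations whose closed solutions have genus zero and one and no
other (Proposition~\ref{prop: onlytori}). However, \emph{if
\be\label{eq: U}
f(0)\ne0,\qquad \sup_{x\ge0}\,4xf'(x)^2<1,\qquad
\sup_{x\ge0}\,\bigl(x^{3/2}|f''(x)|+x^{5/2}|f'''(x)|\bigr)<\infty,
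\ee
then there are closed solutions of every sufficiently large genus}
(Theorem~\ref{thm: genus}). This covers, for example, the relations
$(1-t)H^2+tK=1$ with $0\le t<1$.

Like Wente's, our tori are generated by reflecting a rectangle of
curvature lines. For general~$f$ we have neither the explicit
solutions of Abresch~\cite{Abresch} and Walter~\cite{Walter} nor a
variational principle. Instead, we look for tori that are everywhere
locally close to the cylinder. In this limit the relation drops out, and
the Gauss equation becomes the equation of Euler's elastica. The surface
is a thin, many-sheeted tube about a long figure eight that turns slowly
about an axis. The figure eight already appears in
\cite{Abresch,Walter}, and the picture was suggested by the rotating
vortex filaments of Hasimoto~\cite{Has}. We avoid resonances by
restricting the length of the tube, as Mazzeo and Pacard do
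in~\cite{MP}.

To raise the genus, we insert small necks where a torus almost touches
itself. For constant mean curvature, gluing at points of tangency is due
to Mazzeo, Pacard, and Pollack~\cite{MPP}. In our setting the necks need
not resemble catenoids, and the equation is fully nonlinear in the region
between a neck and the torus. We control that region by the maximum
principle and Harnack's inequality.

All surfaces are connected, oriented, and immersed, and \emph{closed}
means compact without boundary.

\section{The moving frame near a cylinder}\label{sec: frame}

For an immersion $\xb$ with adapted frame field $(\eb_1,\eb_2,\eb_3)$,
write $\d\xb=\eb_i\,\omega_i$ and $\d\eb_i=\eb_j\,\omega_{ji}$. The
structure equations are
\be\label{eq: structure}
\begin{gathered}
\d\omega_1=\omega_{21}\wedge\omega_2,\qquad
\d\omega_2=-\omega_{21}\wedge\omega_1,\\
\d\omega_{31}=\omega_{21}\wedge\omega_{32},\qquad
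\d\omega_{32}=-\omega_{21}\wedge\omega_{31},\qquad
\d\omega_{21}=-\omega_{31}\wedge\omega_{32}.
\end{gathered}
\ee
In a principal frame, $\omega_{3i}=\kappa_i\,\omega_i$. We consider a
relation
\be\label{eq: g}
\kappa_2=g(\kappa_1),\qquad g(0)\ne0,\quad g'(0)<0,
\ee
where $g$ is smooth near~$0$. An elliptic relation has this form near
any cylinder that satisfies it. After a dilation and a choice of
orientation, $g(0)=1$.

Put $E_0=\sqrt{-g'(0)}$. Define functions $E,G,P,Q$ of a small real
variable~$w$ by
\be
E'=G,\quad P'=Q,\quad G'=aE,\quad Q'=aP,\qquad a=-g'(P/E)\,G^2/E^2,
\ee
with $(E,G,P,Q)=(E_0,1,0,1)$ at~$w=0$. Then $EQ-PG\equiv E_0$, so
$(P/E)'=E_0/E^2$ and $(Q/G)'=-aE_0/G^2$. It follows that $Q/G=g(P/E)$.
Since $a(0)=1$,
\be\label{eq: taylor}
E=E_0+w+O(w^2),\quad P=w+\tfrac16w^3+O(w^4),\quad
Q=1+\tfrac12w^2+O(w^3).
\ee

Given a small smooth function $w(x,y)$ on~$\bbR^2$, set
\be\label{eq: forms}
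\begin{gathered}
\omega_1=E\,\d x,\qquad \omega_2=G\,\d y,\qquad
\omega_{31}=P\,\d x,\qquad \omega_{32}=Q\,\d y,\\
\omega_{21}=-w_y\,\d x+a\,w_x\,\d y.
\end{gathered}
\ee
The first four equations in~\eqref{eq: structure} hold identically, and
the last becomes
\be\label{eq: gauss}
\bigl(a(w)w_x\bigr)_x+w_{yy}+P(w)Q(w)=0.
\ee
By Bonnet's Theorem, a solution of~\eqref{eq: gauss} determines an
immersion $\xb:\bbR^2\to\bbE^3$ satisfying~\eqref{eq: g}, unique up to
rigid motion. (Such coordinates go back to Weingarten. In them, Bryant's
differential has constant coefficients.)

Fix a rectangle $[0,\ell_1]\times[0,\ell_2]$, and call a function
on~$\bbR^2$ \emph{even} if it is invariant under reflection in each of
the four sides. For an even solution~$w$, define
\be
\begin{gathered}
\Theta=\int_0^{\ell_2}Q\bigl(w(0,y)\bigr)\,\d y,\qquad
\psi(x)=\int_0^xP\bigl(w(t,0)\bigr)\,\d t,\\
\Pi=\int_0^{\ell_1}E\bigl(w(x,0)\bigr)\cos\psi(x)\,\d x.
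\end{gathered}
\ee

\begin{proposition}\label{prop: mirrors}
If $w$ is an even solution, then $\xb$ carries reflection in each side of
the rectangle to reflection in a plane, the \emph{mirror} of that side.
Suppose that $\pi<\Theta<2\pi$. Then the mirrors of $x=0$ and $x=\ell_1$
are parallel, at signed distance~$\Pi$. The other two are perpendicular
to them and meet at the angle $\Theta$ modulo~$\pi$. If, moreover,
$\Pi=0$ and $\Theta/\pi$ is rational, then $\xb$ is doubly periodic.
\end{proposition}

\begin{proof}
Each reflection of~$\bbR^2$ preserves both fundamental forms, so it is
induced by an isometry of~$\bbE^3$ respecting~$\eb_3$. At a point of the
corresponding side, this isometry reverses one of $\eb_1,\eb_2$ and fixes
the other two frame vectors. It is therefore a reflection. In particular,
$\eb_1$ is constant on $x=0$ and on $x=\ell_1$, while $\eb_2$ is constant
on $y=0$ and on $y=\ell_2$.

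Along $x=0$, the vector $\eb_2$ turns through the angle~$\Theta$, so its
two constant values are independent. Both constant values of~$\eb_1$ are
orthogonal to them, and hence are parallel. Along $y=0$ we have
\be\label{eq: edge}
\xb_x=E\,\bigl(\cos\psi\;\eb_1(0,0)+\sin\psi\;\eb_3(0,0)\bigr),
\ee
which gives the distance~$\Pi$. If $\Pi=0$ and $n\Theta\in\pi\bbZ$, then
$(2\ell_1,0)$ and $(0,2n\ell_2)$ are periods of~$\xb$.
\end{proof}

When $\Pi=0$, we call the common mirror of $x=0$ and $x=\ell_1$
\emph{horizontal}. The other two mirrors are \emph{vertical}, and their
intersection is the \emph{axis}.

\section{Weingarten tori}\label{sec: tori}

By~\eqref{eq: taylor}, there are smooth functions $a_2$ and $a_3$, which
we extend to all of~$\bbR$, such that for small~$w$
\[
\int_0^wa(t)\,\d t=w+w^2a_2(w),\qquad PQ=w+w^3a_3(w),\qquad
a_3(0)=\tfrac23 .
\]
The construction rests on two facts visible here: $PQ$ has no quadratic
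term, and its cubic coefficient does not depend on~$g$.

Let $\sK(k)$ and $\sE(k)$ be the complete elliptic integrals of
modulus~$k$. The function $2\sE/\sK-1$ has negative derivative on~$(0,1)$,
is positive for $k^2\le\frac12$, and tends to~$-1$ as $k\to1$. Let $k_*$
be its zero. From now on $k$ ranges over a compact interval in
$(1/\sqrt2,1)$ with $k_*$ in its interior. Put
\[
\lambda=2\sK/\pi,\qquad \mu=(2k^2-1)\lambda^2,\qquad
A(\xi)=2k\lambda\cn(\lambda\xi,k).
\]
Then $\mu>0$ and $\d\mu/\d k>0$, and $A$ is an even $2\pi$-periodic
solution of the elastica equation
\be\label{eq: elastica}
A''-\mu A+\tfrac12A^3=0.
\ee

We will need to know that
\be\label{eq: lame}
-\partial_\xi^2+\mu-\tfrac32A^2\quad
\text{is invertible on even $2\pi$-periodic functions.}
\ee
To see this, hold $\mu$ fixed. Equation~\eqref{eq: elastica} has the even
solutions $A_t=2t\lambda_t\cn(\lambda_t\xi,t)$, where
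$\lambda_t^2=\mu/(2t^2-1)$. Their period $T(t)=4\sK(t)/\lambda_t$ has
positive derivative. The function $\dot A=\partial_tA_t|_{t=k}$ is an
even solution of the linearized equation, and
$\dot A(\xi+2\pi)-\dot A(\xi)=-T'(k)A'(\xi)\not\equiv0$. Since the even
solutions form a one-dimensional space, none but zero is periodic. This
proves~\eqref{eq: lame}.

For small $\ep>0$, put $\nu=\sqrt{1+\mu\ep^2}$ and
\[
w(x,y)=\ep\,u(\xi,\tau),\qquad \xi=\ep x,\quad\tau=\nu y,\qquad
\ell_1=\pi/\ep,\quad \ell_2=\pi/\nu .
\]
Equation~\eqref{eq: gauss} becomes
\be\label{eq: scaled}
\ep^2u_{\xi\xi}+\nu^2u_{\tau\tau}+u
+\ep^3\bigl(u^2a_2(\ep u)\bigr)_{\xi\xi}+\ep^2u^3a_3(\ep u)=0.
\ee
Let $\cH$ be the Banach algebra of functions of $(\xi,\tau)$ of Sobolev
class $W^{2,2}$ that are even and $2\pi$-periodic in each variable. Call
$\ep$ \emph{admissible} if $1/\ep$ has distance at least~$\frac13$
from~$\bbZ$.

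\begin{proposition}\label{prop: solve}
Let $u_*=A(\xi)\cos\tau$. For small admissible~$\ep$,
equation~\eqref{eq: scaled} has a smooth solution $u\in\cH$, depending
smoothly on~$(\ep,k)$, with
\[
\|u-u_*\|_{\cH}+\|\partial_k(u-u_*)\|_{\cH}=O(\ep^2).
\]
The linearization of~\eqref{eq: scaled} at~$u$ has no kernel in~$\cH$.
\end{proposition}

\begin{proof}
The operator $-\ep^2\partial_\xi^2-\nu^2\partial_\tau^2-1$ multiplies
$\cos j\xi\,\cos m\tau$ by $D_{jm}=\ep^2j^2+\nu^2m^2-1$. We have
\[
|D_{j0}|\ge\tfrac19\ep(1+\ep^2j^2),\qquad D_{j1}=\ep^2(j^2+\mu),\qquad
D_{jm}\ge1+\ep^2j^2\quad(m\ge2).
\]
For the first inequality, use $|1-\ep j|\ge\ep/3$ when $\ep j\le2$, and
$|1-\ep j|\ge(1+\ep j)/3$ otherwise. Put $d_{jm}=D_{jm}$ for $m\ne1$ and
$d_{j1}=\ep^2(1+j^2)$. Let $S$, $M_2$, $M_3$ be the Fourier multipliers
$D_{jm}/d_{jm}$, $\ep^3j^2/d_{jm}$, $\ep^2/d_{jm}$. Then
\eqref{eq: scaled} is equivalent to
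\[
\cF(u):=Su+M_2\bigl(u^2a_2(\ep u)\bigr)-M_3\bigl(u^3a_3(\ep u)\bigr)=0,
\]
and the multipliers satisfy
\[
\begin{array}{l|ccc}
 & m=0 & m=1 & m\ge2\\ \hline
S= & 1 & (j^2+\mu)/(1+j^2) & 1\\
|M_2|\le & 9\min(1,\ep^2j^2) & \ep & \ep\min(1,\ep^2j^2)\\
|M_3|\le & 9\ep & 1/(1+j^2) & \ep^2
\end{array}
\]
The $k$-derivatives of $M_2$ and $M_3$ obey the same bounds up to a
constant factor, and $\partial_kS$ is bounded. Thus $\cF:\cH\to\cH$ is
smooth, and $D^2\cF$ and $\partial_kD\cF$ are bounded on bounded sets,
uniformly in~$\ep$.

We claim that $\cF(u_*)$ and its $k$-derivative are~$O(\ep^2)$. Since
$u_*$ is smooth, factors of~$j^2$ are harmless. This disposes of the
modes $m\ge2$ and of the $M_2$ term for $m=0$. Next, odd powers of~$u_*$
have no component with $m=0$, and even powers have none with $m=1$. Hence
the $M_3$ term for $m=0$ and the $M_2$ term for $m=1$ are~$O(\ep^2)$, and
the coefficient of $\cos\tau$ in $u_*^3a_3(\ep u_*)$ is
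$\frac12A^3+O(\ep^2)$. The claim now follows from~\eqref{eq: elastica}.

Write $v=\sum v_m(\xi)\cos m\tau$. Up to an operator of norm~$O(\ep)$,
the components of $D\cF(u_*)v$ are
\[
\begin{aligned}
&v_m &&(m\ge2),\\
&(1-\partial_\xi^2)^{-1}
 \bigl(-v_1''+\mu v_1-\tfrac32A^2v_1-\tfrac12A^2v_3\bigr) &&(m=1),\\
&v_0+a_2(0)\,M_2(Av_1) &&(m=0).
\end{aligned}
\]
This system is triangular, with uniformly bounded entries.
By~\eqref{eq: lame}, $D\cF(u_*)$ has a uniformly bounded inverse. The
contraction mapping principle gives a solution $u=u_*+v$ with
$v=O(\ep^2)$, and $D\cF(u)$ also has a uniformly bounded inverse. Smooth
dependence follows from the implicit function theorem. Differentiating
$\cF(u_*+v)=0$ in~$k$ gives $\partial_kv=O(\ep^2+\|v\|)=O(\ep^2)$.
Finally, $w$ is a H\"older continuous weak solution of the elliptic
equation~\eqref{eq: gauss}, so it is smooth.
\end{proof}

\begin{proposition}\label{prop: periods}
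For small admissible~$\ep$, we have $\partial_k\Pi<0$, and $\Pi$ vanishes
at a unique value $k=k(\ep)$. Along this curve $\pi<\Theta<2\pi$. For
every large integer~$N$, the function $\Theta(\ep,k(\ep))$ is not
constant on the interval $N+\frac13\le1/\ep\le N+\frac23$.
\end{proposition}

\begin{proof}
By \eqref{eq: taylor} and Proposition~\ref{prop: solve},
$\psi=\psi_*+O(\ep^2)$, where
\[
\psi_*(\xi)=\int_0^\xi A=2\arcsin\bigl(k\sn(\lambda\xi,k)\bigr).
\]
Now $\cos\psi_*=2\dn^2(\lambda\xi,k)-1$ and
$\int_0^\pi A\cos\psi_*\,\d\xi=\sin\psi_*(\pi)=0$. Therefore
\[
\ep\Pi=\int_0^\pi(E_0+\ep A)\cos\psi_*\,\d\xi+O(\ep^2)
=\pi E_0\,(2\sE/\sK-1)+O(\ep^2),
\]
and this expansion may be differentiated once in~$k$. This gives the
first assertion, with $k(\ep)$ smooth and $k(\ep)=k_*+O(\ep^2)$.

Since $\int_0^\pi u_*^3\,\d\tau=0$, we also have
\[
\Theta=\frac\pi\nu\Bigl(1+\tfrac14\ep^2A(0)^2\Bigr)+O(\ep^4)
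=\pi+\tfrac\pi2\lambda^2\ep^2+O(\ep^4).
\]
So $\Theta(\ep,k(\ep))=\pi+\frac\pi2\lambda(k_*)^2\ep^2+O(\ep^4)$. On the
given interval, $\ep^2$ varies by an amount comparable to~$N^{-3}$, while
the error term is~$O(N^{-4})$.
\end{proof}

\begin{theorem}\label{thm: tori}
Let $g$ be smooth near~$0$, with $g(0)\ne0$ and $g'(0)<0$. Then there is
a sequence of smooth immersed tori in~$\bbE^3$ satisfying
$\kappa_2=g(\kappa_1)$. Their principal curvatures converge uniformly to
$0$ and~$g(0)$, and their diameters tend to infinity.
\end{theorem}

\begin{proof}
Each interval in Proposition~\ref{prop: periods} contains a value
of~$\ep$ for which $\Theta/\pi$ is rational.
Proposition~\ref{prop: mirrors} then gives a torus, on which $w=O(\ep)$.
Since $0<\psi_*<\pi$ on~$(0,\pi)$, equation~\eqref{eq: edge} shows that
\be\label{eq: diam}
|\xb(\ell_1,0)-\xb(0,0)|\ge c/\ep
\ee
for a constant $c>0$.
\end{proof}

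We can now answer Hopf's question.

\begin{theorem}\label{thm: main}
For an elliptic relation $H=f(H^2-K)$, the following are equivalent:
\begin{enumerate}
\item It is satisfied by a closed surface in $\bbE^3$ other than a round
sphere.
\item It is satisfied by a circular cylinder; that is, $f(x)^2=x$ for
some~$x>0$.
\item It is satisfied by infinitely many immersed tori with pairwise
non-congruent images.
\end{enumerate}
\end{theorem}

\begin{proof}
Theorem~\ref{thm: tori} shows that (2) implies~(3), and clearly (3)
implies~(1). Suppose that (2) fails and that there is a closed solution.
On it, $K=f(x)^2-x$ with $x=H^2-K$, and $K$ is positive somewhere. Since
$f(x)^2-x$ has no zero in~$(0,\infty)$, we get $f(x)^2\ge x$ for
all~$x\ge0$. Under this condition every closed solution is a round
sphere~\cite[Corollary~2]{Bryant}.
\end{proof}

The tori in Theorem~\ref{thm: main} cannot be replaced by surfaces of any
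higher genus.

\begin{proposition}\label{prop: onlytori}
For small $t>0$, the elliptic relation with $f(x)=\sqrt{1+x}-t$ is
satisfied by a sphere and by tori, but by no closed surface of genus
greater than one.
\end{proposition}

\begin{proof}
For $0<t<1$ we have $f(0)\neq0$, and $\sqrt{1+x}-\sqrt x=t$ has a
positive root. So the sphere and the tori exist. The relation says that
$\kappa_1+t$ and $\kappa_2+t$ are positive with product~$1$. Hence the
parallel surface $\xb-\eb_3/(1+t)$ is immersed. Its principal curvatures
$\tilde\kappa_i=(1+t)\kappa_i/(1+t+\kappa_i)$ satisfy
\[
\tilde\kappa_1+\tilde\kappa_2=1-t^2,\qquad \tilde\kappa_i>-t(1+t),
\]
and so are bounded.

Suppose that closed solutions of genus at least two exist for a sequence
$t\to0$. Each has an umbilic, which we take as base point. A subsequence
of the parallel surfaces converges smoothly, in the pointed sense, to a
complete surface with $H=\frac12$, $K\ge0$, and an umbilic. By Klotz and
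Osserman~\cite{KO}, a complete surface with $H=\frac12$ and $K\ge0$ is a
sphere or a cylinder. The limit is therefore a sphere. Since it is
compact, the approximating surfaces are eventually spheres, a
contradiction.
\end{proof}

\section{Weingarten surfaces of large genus}\label{sec: genus}

In this section we assume~\eqref{eq: U}. The relation then reads
$\kappa_2=g(\kappa_1)$, where $g$ is an involution of~$\bbR$ with
$g(0)\ne0$ and $\Lambda^{-1}\le-g'\le\Lambda$ for some~$\Lambda$. We write
$\cW=H-f(H^2-K)$ for any surface.

The plan is to attach half of a small neck to the rectangle
of~\S\ref{sec: tori}, at a point whose tangent plane contains the axis.
The waist of the neck will lie in a third vertical mirror. We then have
two parameters with which to make two angles rational.

By Proposition~\ref{prop: periods}, there is a compact interval of small
admissible~$\ep$ on which $\Theta(\ep,k(\ep))$ has nonzero derivative. We
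fix it, and index the corresponding immersions~$\xb$ by $\Theta$, which
ranges over a compact interval~$\cI$. Constants may now depend on this
choice.

\begin{proposition}\label{prop: nondeg}
For $\Theta\in\cI$ and $0<\alpha<1$, the linearization of~$\cW$ under
normal variations of~$\xb$ is an isomorphism from even $C^{2,\alpha}$
functions to even $C^\alpha$ functions.
\end{proposition}

\begin{proof}
The operator has index zero, since it can be joined to the Laplacian
through elliptic operators commuting with the reflections. Let $J$ be an
even function in its kernel, and put $\xb_t=\xb+tJ\eb_3$. These
immersions have the same mirrors as~$\xb$. All equations in the rest of
the proof are understood modulo~$t^2$. In this sense $\xb_t$
satisfies~\eqref{eq: g}.

Take the principal frame of~$\xb_t$. Define $w_t$ by
$(P/E)(w_t)=\kappa_1$, and define forms $\theta_i$ by
$\omega_1=E(w_t)\theta_1$ and $\omega_2=G(w_t)\theta_2$. Then
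$\omega_{31}=P\theta_1$ and $\omega_{32}=Q\theta_2$.
By~\eqref{eq: structure}, $\d\omega_{31}=\kappa_2\,\d\omega_1$ and
$\d\omega_{32}=\kappa_1\,\d\omega_2$. In these two equations the terms
containing $\d w_t$ cancel, leaving $(EQ-PG)\,\d\theta_i=0$. So
$\theta_1=\d x_t$ and $\theta_2=\d y_t$ for new coordinates $(x_t,y_t)$.
Each reflection preserves one $\theta_i$ and reverses the other. We may
therefore take the four reflections to be those in the sides of a
coordinate rectangle $[0,\ell_1(t)]\times[0,\ell_2(t)]$.

In the new coordinates, \eqref{eq: forms} holds and $w_t$ is an even
solution of~\eqref{eq: gauss}. The map $(\ep,k)\mapsto(\ell_1,\ell_2)$ is
a local diffeomorphism. By the last assertion of
Proposition~\ref{prop: solve}, $w_t$ is the solution constructed there
for some $(\ep_t,k_t)$. The mirrors do not move, so $\Pi$ and $\Theta$
are constant. By Proposition~\ref{prop: periods} and the choice of~$\cI$,
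the differential of $(\ep,k)\mapsto(\Pi,\Theta)$ is invertible. Hence
$(\ep_t,k_t)$ is constant.

Thus $\xb_t$ is a reparametrization of~$\xb$ followed by a rigid motion.
The motion preserves three planes with independent normals, so it is
trivial. Consequently $J\eb_3$ is tangent to the surface, and $J=0$.
\end{proof}

Next we locate the neck. Put the origin where the axis meets the
horizontal mirror. The edges $x=0$ and $x=\ell_1$ have length close
to~$\pi$. By~\eqref{eq: diam}, one of them is far from the origin, and
after relabelling it is $x=0$. At both ends of this edge, $\xb$ is
parallel to~$\eb_3$. Along the edge, $\xb/|\xb|$ is almost constant,
while $\eb_3$ turns through almost exactly~$\pi$. So $\xb\cdot\eb_3$
vanishes at some~$y_0$. Its derivative there is
$-Q\,\xb\cdot\eb_2=\pm Q|\xb|\ne0$. After shrinking~$\cI$, we can take
$y_0$ to be continuous in~$\Theta$.

For $|s|\le s_0$, with $s_0$ small, let $p_s=\xb(0,y_0+s)$. The tangent
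plane at~$p_s$ is vertical. Its signed distance $\Delta(s)$ from the axis
vanishes at $s=0$, and we choose the sign so that $\Delta$ is strictly
increasing. Let $\beta$ be the polar angle about the axis, measured from
the mirror of $y=0$ and increasing in the direction of~$\eb_3$ at~$p_0$.
Since the edge curves towards~$\eb_3$,
\be\label{eq: side}
\beta\bigl(p_s+t\,\eb_3(p_s)\bigr)>\beta(p_0)\qquad
\text{for $|s|\le s_0$ and small $t>0$.}
\ee

Use Euclidean coordinates $(x_1,x_2,z)$ centered at~$p_s$, along
$\eb_1,\eb_2,-\eb_3$, and polar coordinates $(r,\theta)$ in the plane
$z=0$. The horizontal mirror is $x_1=0$. A bar denotes the mean over a
circle, as in~$\bar v(r)$. We orient all graphs by the direction of
increasing~$z$. This reverses the orientation of~$\xb$ and replaces $f$
by~$-f$, which does not affect~\eqref{eq: U}. We keep the names $f$, $g$,
and~$\cW$ for the new orientation.

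Dilation by $1/\rho$ replaces $f$ and $g$ by
$f_\rho(x)=\rho f(x/\rho^2)$ and $g_\rho(\kappa)=\rho g(\kappa/\rho)$.
By~\eqref{eq: U}, these are bounded in $C^3$ on compact sets not
containing~$0$, uniformly for small~$\rho$. Every sequence $\rho\to0$ has
a subsequence along which they converge locally uniformly, and in $C^2$
away from~$0$. We let $\rho=0$ stand for any such limit. Note that
$g_0(0)=0$.

The \emph{model neck} $\cC_\rho$ is the surface of revolution whose
profile curve, parametrized by arclength $\sigma\ge0$, solves
\[
r'=\cos\vt,\quad z'=\sin\vt,\quad \vt'=g_\rho(r^{-1}\sin\vt),\qquad
(r,z,\vt)(0)=(1,0,\pi/2).
\]
It meets the plane $z=0$ orthogonally along its \emph{waist} $\sigma=0$.
The curvature $\kappa=r^{-1}\sin\vt$ satisfies
\be\label{eq: kappa}
r\,\d\kappa/\d r=g_\rho(\kappa)-\kappa .
\ee
For $\rho=0$ this gives $r^{-\Lambda}\le\sin\vt\le r^{-1/\Lambda}$. So,
given~$R$, the neck $\cC_\rho$ is an increasing graph $z=c_\rho(r)$
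without umbilics over $1<r\le4R$ once $\rho$ is small. Below, $C_R$
denotes a constant that may depend on~$R$.

\begin{proposition}\label{prop: neck}
There is a constant $C_0$ with the following property. Let $R\ge4$, and
let $\phi\in C^{2,\alpha}(S^1)$ have mean zero. If $\rho$ and
$\|\phi\|_{2,\alpha}$ are small, depending on~$R$, then there is an
annulus satisfying the relation~$f_\rho$ such that:
\begin{enumerate}
\item Along its inner boundary it meets a plane through the origin
orthogonally. This plane makes an angle at most $C_R\|\phi\|_{2,\alpha}$
with $z=0$.
\item Its outer part is the graph of $c_\rho+v$ over $\frac32\le r\le R$,
where $v=\bar v(2)+\phi$ on $r=R$ and
$\|v\|_{2,\alpha}\le C_R\|\phi\|_{2,\alpha}$.
\item The function $\hat\chi=v|_{r=2}-\bar v(2)$ satisfies
\[
\|\hat\chi\|_\infty\le C_0R^{-1}\|\phi\|_\infty
+C_R\|\phi\|_{2,\alpha}^2,\qquad
\|\hat\chi\|_{C^3}\le C_R\|\phi\|_{2,\alpha}.
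\]
\end{enumerate}
The annulus depends continuously on $\rho>0$ and~$\phi$, and is symmetric
in $x_1$ if $\phi$ is.
\end{proposition}

\begin{proof}
On $\cC_\rho\cap\{r\le R\}$, choose a rotationally invariant transverse
field~$\nb$, equal to the unit normal near the waist and to $\partial_z$
for $r\ge\frac54$. Displace the surface by~$v\nb$. Then apply a small
rotation whose rotation vector $\gamma$ lies in the plane $z=0$, cut off
so that it is rigid near the waist and trivial for $r\ge\frac54$. We
impose the Weingarten relation and the boundary conditions
\[
v_\sigma=0\ \text{ and }\ \int v\,\mathrm e^{\pm\mathrm i\theta}\,\d\theta=0
\ \text{ on }\sigma=0,\qquad v-\bar v(2)=\phi\ \text{ on }r=R.
\]
The linearized problem for $(v,\gamma)$ has index zero. Indeed, it is a
finite-rank modification of the Neumann--Dirichlet problem, with two
extra unknowns and two extra conditions.

In the linearized problem, the normal component of the total displacement
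satisfies the linearized Weingarten equation. Its Fourier coefficient
$J=J_m(\sigma)$ therefore solves
\be\label{eq: jacobi}
J''+g_\rho(\kappa)^2J
+|g_\rho'(\kappa)|\Bigl(\frac{r'}{r}J'+\kappa^2J-\frac{m^2}{r^2}J\Bigr)=0,
\ee
and $J=v_m\cos\vt$ for $r\ge\frac32$.

For $m=0$ we have $J'(0)=0$, so $J$ is a multiple of the field obtained
by varying the radius of the waist. The corresponding variation
of~$\kappa(r)$ solves the linearization of~\eqref{eq: kappa} and equals
$-g_\rho(1)\ne0$ at $r=1$. It therefore never vanishes, so $v_0$ is
strictly monotone for $r\ge\frac32$ unless $J=0$. The condition
$v_0(R)=v_0(2)$ forces $J=0$.

For $|m|=1$, translations and rotations give the solutions
\[
j_1=\sin\vt,\qquad j_2=r\cos\vt+z\sin\vt .
\]
Here $j_1>0$, while $j_2(0)=0$ and $j_2>0$ elsewhere. The boundary
conditions give $J(0)=0$, so $J/j_2$ is constant. Since $j_2'(0)\ne0$,
the Neumann condition determines~$\gamma$ from this constant.

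For $|m|\ge2$, use $T=j_2/j_1$ as the independent variable. It increases
from~$0$, because the Wronskian of $j_1,j_2$ does not vanish. For
$Y=J/j_1$, equation~\eqref{eq: jacobi} becomes
\[
Y_{TT}=(m^2-1)\,b\,Y,\qquad Y_T(0)=0,\qquad
b=|g_\rho'(\kappa)|\,(rT')^{-2}>0.
\]
Normalize $Y(0)=1$. Then $Y\ge1$ is convex, so $(Y-1)/T$ increases. Also
$Y_{TT}\ge3b$, so $Y\le C(Y-1)$ for $r\ge\frac32$, with $C$ independent
of $m$, $\rho$, and~$R$. Since $Y/T=J/j_2$, we conclude that for all
$m\ne0$
\[
|J/j_2|(r)\le C\,|J/j_2|(R)\qquad(\tfrac32\le r\le R).
\]

It follows that the linearized problem has no kernel. Its inverse is
bounded uniformly in~$\rho$, by the compactness of the family~$g_\rho$.
Moreover, $j_2/\cos\vt\ge r$, so $|v_m(r)|\le C|\phi_m|/R$ for
$\frac32\le r\le3$. Parseval's identity and interior estimates give
$|v|\le C_0R^{-1}\|\phi\|_\infty$ on $r=2$, for the linearized solution.

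Because of the $C^3$ bounds on~$f_\rho$, the implicit function theorem
applies uniformly in~$\rho$. It gives a locally unique solution,
differing from the linearized one by $O(\|\phi\|_{2,\alpha}^2)$. Finally,
$v_\theta$ solves the linearization of the graph equation at $c_\rho+v$.
The interior Schauder estimate for~$v_\theta$ gives the bound on
$\|\hat\chi\|_{C^3}$.
\end{proof}

We turn to the region between the neck and the torus. Let
$F[U]=F(DU,D^2U)$ be the value of~$\cW$ on the graph of~$U$. Choose $L$
so that all limiting necks~$\cC_0$ have slope at most $L-1$ for
$r\ge\frac32$. We modify $F$ by composing its first argument with a
smooth compactly supported map that is the identity on $|DU|\le L$. Then
$F$ is uniformly elliptic, and its derivative in the first argument is
$O(|D^2U|)$. The same holds, with the same constants, for the rescaled
operators $F_\rho[V]=\rho F(DV,D^2V/\rho)$ and their limits. We will use
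two standard facts.

\smallskip
\noindent(A) \emph{If $F_\rho[U_1]=F_\rho[U_2]$, then $U_1-U_2$ solves a
uniformly elliptic linear equation $a_{ij}Z_{ij}+b_iZ_i=0$ with
$|b|\le C|D^2U_1|$.} So the strong maximum principle applies. If
$|b|\le C/r$, then a solution that is nonnegative on $r_1/2<r<2r_1$
satisfies Harnack's inequality near the circle $r=r_1$, with a constant
independent of~$r_1$ (see~\cite[\S9.8]{GT}).

\smallskip
\noindent(B) \emph{Bounded solutions of $F_\rho=0$ satisfy interior
$C^{2,\alpha'}$ estimates, and boundary $C^{2,\alpha'}$ estimates for
$C^{2,1}$ Dirichlet data, for some $\alpha'>0$ and uniformly in
$0<\rho\le1$.} Indeed, a solution satisfies a uniformly elliptic equation
$a_{ij}U_{ij}=\rho f(0)$. In two variables this gives a H\"older estimate
for~$DU$ (see \cite[\S12.2]{GT} and \cite[Theorem~1.1]{SS}). One then
regards $DU$ as a H\"older coefficient, and uses Nirenberg's
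$C^{2,\alpha}$ estimate in the plane~\cite{Nir} together with
\cite[Chapter~8]{CC} and \cite[Theorem~1.2]{SS}.

\smallskip
By (A), (B), and the method of continuity, the Dirichlet problem for
$F=0$ on a disc or an annulus has a unique solution, depending
continuously on the data. From now on we fix $\alpha<\alpha'$.

Near $p_s$, the surface $\xb$ is the graph of a function~$u_0$ over a
small disc $B=\{r\le r_0\}$, with $|Du_0|\le\frac14$. We choose
$\delta>0$ and then $r_0$ so small that $r^{1-\delta}$ is a subsolution,
on $B\setminus\{0\}$, of every equation in~(A) with
$|D^2U_1|\le|D^2u_0|+1$. This is possible because the eigenvalues of its
Hessian are $(1-\delta)r^{-1-\delta}$ and
$-\delta(1-\delta)r^{-1-\delta}$.

Let $e$ be a small Lipschitz function, symmetric in~$x_1$ and supported
in $r_0/4\le r\le r_0/2$. Regard it as a function on the part of~$\xb$
over~$B$, and extend it to an even function, vanishing away from the
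reflected copies of that part. Choose a transverse field along~$\xb$ that
respects the reflections, equals $\partial_z$ over a neighborhood of~$B$,
and depends continuously on~$(s,\Theta)$. By
Proposition~\ref{prop: nondeg}, there is a unique small even displacement
$\tilde\xb$ of~$\xb$ along this field with $\cW=e$. Over~$B$ it is the
graph of a function~$\tilde u$, and
\[
F[\tilde u]=e,\qquad \|\tilde u-u_0\|_{2,\alpha}\le C\|e\|_{0,1}.
\]
Let $U_0$ solve $F[U_0]=0$ in~$B$, with $U_0=\tilde u$ on~$\partial B$.
These boundary values are bounded in every~$C^j$, since $e$ vanishes
near~$\partial B$. By (A) and~(B),
\be\label{eq: U0}
|U_0-u_0|\le C\|e\|_{0,1},\qquad\text{and}\qquad
U_0\to u_0\ \text{in $C^2(B)$ as $e\to0$.}
\ee

Now let $\chi\in C^{2,1}(S^1)$ have mean zero, and let $h\in\bbR$. Let
$U$ solve $F[U]=0$ on $2\rho\le r\le r_0$, with
\[
U=U_0\ \text{ on }r=r_0,\qquad
U=\bar U_0(2\rho)-h+\rho\chi\ \text{ on }r=2\rho.
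\]
Fix a smooth radial cutoff $\zeta$, equal to~$0$ for $r\le r_0/4$ and
to~$1$ for $r\ge r_0/2$. Put
\[
\begin{gathered}
Z=U-U_0,\qquad \hat e=F[U_0+\zeta Z],\\
V(r,\theta)=\bigl(U(\rho r,\theta)-\bar U(2\rho)\bigr)/\rho,\qquad
\phi=V|_{r=R}-\bar V(R).
\end{gathered}
\]

\begin{proposition}\label{prop: middle}
There is a constant $C_1$ with the following property. Let $R\ge4$. If
$\rho$, $\|e\|_{0,1}$, and $\|\chi\|_{2,1}$ are small, depending on~$R$,
then there is a unique~$h$, continuous in the data, for which
\be\label{eq: norm}
\bar V(R)=c_\rho(R)-c_\rho(2).
\ee
For this $h$ the following hold, uniformly in $s$ and~$\Theta$.
\begin{enumerate}
\item $|DU|\le L$ and $\rho/C_R\le h\le C_R\,\rho^\delta$.
\item $\|\phi\|_\infty\le C_1\|\chi\|_\infty+o(1)$ and
$\|\phi\|_{2,\alpha}\le C_R\|\chi\|_\infty+o(1)$, where $o(1)\to0$ as
$(\rho,e)\to0$.
\item $\|\hat e\|_{C^1}/h\to0$ as $(\rho,e,\chi)\to0$.
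\end{enumerate}
\end{proposition}

\begin{proof}
By the strong maximum principle, $\bar V(R)$ is a strictly increasing
continuous function of~$h$. By~(A), $Z$ solves a linear equation whose
coefficients are bounded independently of $h$ and~$\rho$. As
$h\to\pm\infty$, the boundary values of $1+Z/h$ tend to~$0$ on the inner
circle and equal~$1$ on the outer one. A radial barrier then bounds
$1+Z/h$ below by a positive constant on $r=R\rho$. So
$\bar V(R)\to\pm\infty$, and \eqref{eq: norm} determines~$h$.

\emph{Growth.} Let $\omega=\max_{r=2\rho}|Z+h|$. Since $Du_0(0)=0$, we
have $\omega=o(\rho)$ as $(\rho,e,\chi)\to0$, and \eqref{eq: norm} gives
\[
\bar Z(R\rho)+h=\rho\bigl(c_\rho(R)-c_\rho(2)\bigr)+o(\rho).
\]
The maximum principle gives $Z+h\le\max(h,\omega)$, and hence
$h\ge\rho/C_R$. It also shows that $Z^+=Z+h+\omega$ is nonnegative. The
mean of $Z^+$ on $r=R\rho$ is at most $C_R\rho$. For
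$R\rho\le r_1\le r_0$, compare $Z^+$ on $2\rho\le r\le r_1$ with a
multiple of the subsolution $r^{1-\delta}-(2\rho)^{1-\delta}$. This shows
that $\min_{r=r_1}Z^+\le C_R\rho^\delta r_1^{1-\delta}$. Taking $r_1=r_0$
gives $h\le C_R\rho^\delta$. Harnack's inequality and the maximum
principle now give
\be\label{eq: growth}
0\le Z^+\le C_R\,\rho^\delta r^{1-\delta}\qquad(2\rho\le r\le r_0).
\ee

\emph{The limit at scale $\rho$.} Take any sequence $(\rho,e,\chi)\to0$.
By \eqref{eq: growth} and~(B), a subsequence of the functions~$V$
converges in $C^{2,\alpha}$ on compact subsets of $\{r\ge2\}$. The limit
$V_\infty=\lim Z^+(\rho\,\cdot)/\rho$ is a nonnegative solution of
$F_0=0$. It vanishes on $r=2$ and satisfies~\eqref{eq: norm}. We claim
that
\be\label{eq: limit}
V_\infty=c_0-c_0(2).
\ee

For $0<t\le1$, let $c^t$ be the radial function on $r\ge2$ that vanishes
at $r=2$ and has slope angle~$\vt_t$, where
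$\sin\vt_t(r)=t\sin\vt(r/t)$. Put $c^0=0$. These functions solve $F_0=0$,
since \eqref{eq: kappa} is invariant under scaling of~$r$. They satisfy
$|D^2c^t|\le C/r$, and $c^1=c_0-c_0(2)$. By~\eqref{eq: kappa},
$1\le\partial\log\sin\vt_t/\partial\log t\le1+\Lambda$. As $\cos\vt_t$ is
bounded below, it follows that
\be\label{eq: family}
c^t\le t\,c^1,\qquad 0\le\partial_tc^t\le C\,c^1 .
\ee
Let $t\in[0,1]$ be the largest number with $V_\infty\ge c^t$, and suppose
that $t<1$. Every circle $r=r_1\ge R$ contains a point where
$V_\infty\ge c^1$, for otherwise the strong maximum principle would
contradict~\eqref{eq: norm}. At that point,
$V_\infty-c^t\ge(1-t)c^1$. By Harnack's inequality,
$V_\infty-c^t\ge(1-t)c^1/C$ for all $r\ge R$. By~\eqref{eq: family},
there is then a $t'>t$ with $V_\infty\ge c^{t'}$ for $r\ge R$. The maximum
principle extends this to $r\ge2$, a contradiction. So $V_\infty\ge c^1$.
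The two functions have the same mean on $r=R$, so they coincide. This
proves~\eqref{eq: limit}.

\emph{The gradient.} Apply (B) to $U$ and $U_0$ after rescaling a circle
of radius~$r$ to unit size. By~\eqref{eq: growth}, the rescaled functions
differ by a constant plus $O((\rho/r)^\delta)$. By interpolation,
$|DU-DU_0|\le\frac12$ for $r\ge R'\rho$, if $R'$ is large enough. For
$r\le R'\rho$, the bound $|DU|\le L$ follows from~\eqref{eq: limit}. This
completes the proof of~(1).

\emph{Dependence on $\chi$.} Let $V^*$ be the function $V$ for the data
$(\rho,e,0)$. By~\eqref{eq: limit}, its function $\phi$ is $o(1)$ in
$C^{2,\alpha}$, and $|D^2V^*|\le C/r$ for $r\le2R$, with $C$ independent
of~$R$. The difference $V-V^*$ equals $\chi$ on the inner boundary, is
constant on the outer boundary, and has mean zero on $r=R$. According to
the sign of that constant, one of the two functions
$\|\chi\|_\infty\pm(V-V^*)$ is nonnegative. Harnack's inequality then
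gives $|V-V^*|\le C_1\|\chi\|_\infty$ near $r=R$. There, both graphs are
$C^{2,\alpha}$-close to a translate of~$\cC_\rho$, which has no umbilics.
So the linear equation for $V-V^*$ has coefficients bounded
in~$C^\alpha$, and the Schauder estimate completes the proof of~(2).

\emph{The error term.} The functions $Z/h$ are uniformly bounded. Near
$\partial B$ they are $O(r_0-r)$, by a barrier argument. On compact
subsets of the open punctured disc, $U$ and $U_0$ converge smoothly
to~$u_0$. Hence $Z/h$ subconverges smoothly there to a bounded solution
of the linearization of $F$ at~$u_0$, vanishing on~$\partial B$. This
equation has smooth coefficients on~$B$ and no term of order zero.
Comparison with small multiples of its Green's function, with pole at the
origin, shows that the limit is zero. Since $\|\hat e\|_{C^1}$ is
controlled by the $C^3$ norm of~$Z$ on $r_0/4\le r\le r_0/2$, this
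proves~(3).
\end{proof}

We can now assemble the three pieces.

\begin{theorem}\label{thm: genus}
Suppose that $f$ satisfies~\eqref{eq: U}. Then there is an integer $n_0$
such that, for every $n\ge n_0$, there is a smooth closed immersed
surface of genus $n+1$ in~$\bbE^3$ satisfying $H=f(H^2-K)$.
\end{theorem}

\begin{proof}
Fix $R\ge\max(4,4C_0C_1)$. Given $\Theta$, $\rho$, and $(\chi,e,s)$, with
$\chi$ and $e$ symmetric in~$x_1$, Proposition~\ref{prop: middle}
produces $U$, $\phi$, and~$\hat e$. From $\phi$,
Proposition~\ref{prop: neck} produces an annulus and a
function~$\hat\chi$. For small data,
\be\label{eq: selfmap}
\begin{gathered}
\|\hat\chi\|_\infty\le\tfrac12\|\chi\|_\infty+o(1),\qquad
\|\hat\chi\|_{C^3}\le C\|\chi\|_\infty+o(1),\\
\|\hat e\|_{C^1}\le C\rho^\delta,
\end{gathered}
\ee
where $o(1)\to0$ as $(\rho,e)\to0$.

Scale the annulus by~$\rho$, and translate it along the $z$-axis until
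its mean height over $r=2\rho$ is~$\bar U(2\rho)$. The plane of its waist
then passes through $q=(0,0,z_0)$, where
\be\label{eq: z0}
z_0=\bar U_0(2\rho)-h-\rho\bigl(c_\rho(2)+\bar v(2)\bigr).
\ee
By symmetry this plane is vertical. Its signed distance $\hat\Delta$ from
the axis satisfies
\be\label{eq: dist}
|\hat\Delta-\Delta(s)|\le C\|\chi\|_\infty+o(1).
\ee
Let $\hat s$ be the point of $[-s_0,s_0]$ nearest to $s-\hat\Delta$.

Let $\cK$ be the set of triples $(\chi,e,s)$ of the above kind with
\[
\|\chi\|_\infty\le\eta,\qquad \|\chi\|_{2,1}\le\sqrt\eta,\qquad
\|e\|_{0,1}\le\eta',\qquad |s|\le s_0 .
\]
It is compact and convex in $C^{2,\alpha}\times C^\alpha\times\bbR$.
Choose $\eta$, then $\eta'$, and then $\rho_2$ sufficiently small.
By~\eqref{eq: selfmap}, the continuous map
$(\chi,e,s)\mapsto(\hat\chi,\hat e,\hat s)$ sends $\cK$ to itself for all
$0<\rho\le\rho_2$ and $\Theta\in\cI$. By~\eqref{eq: dist}, $\hat\Delta$
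has the sign of~$s$ when $s=\pm s_0$. Schauder's theorem gives a fixed
point, and $\hat\Delta=0$ at every fixed point.

At a fixed point the pieces fit together. The functions $\tilde u$ and
$U_0+\zeta Z$ both solve $F=e$ in~$B$ and agree on~$\partial B$. By~(A)
they are equal, so $\tilde u=U$ for $r\ge r_0/2$. Likewise, $U$ and the
scaled annulus solve $F=0$ over $2\rho\le r\le R\rho$. They have the same
boundary values, by \eqref{eq: norm} and because $\hat\chi=\chi$, so they
are equal too. Use $\tilde\xb$ outside the disc $r\le r_0/2$, the graph
of~$U$ inside it, and the annulus near the center. The result satisfies
$\cW=0$, since the modification of~$F$ plays no role when $|DU|\le L$.

This operation replaces a half-disc on the edge $x=0$ of the rectangle by
half of an annulus, producing an immersed right-angled hexagon. Its sides
lie alternately in the horizontal mirror and in three vertical planes,
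and it meets all of these planes orthogonally. The vertical planes
contain the axis. Their polar angles, modulo~$\pi$, are $0$, $\pm\Theta$,
and~$\beta(q)$.

Next we show that $\beta(q)$ can be prescribed. At a fixed point,
$e=\hat e$. By \eqref{eq: U0} and Proposition~\ref{prop: middle},
\[
\bar U_0(2\rho)\le C\|\hat e\|_{C^1}+C\rho^2<h,
\]
provided $\eta$, $\eta'$, and $\rho_2$ were chosen small enough. Hence
$z_0<0$ by~\eqref{eq: z0}, and $\beta(q)>\beta(p_0)$
by~\eqref{eq: side}. By compactness there is a $\beta_1>0$ such that
\[
\beta(q)>\beta(p_0)+2\beta_1\quad
\text{at all fixed points with $\rho=\rho_2$ and $\Theta\in\cI$.}
\]
As $\rho\to0$, on the other hand, \eqref{eq: selfmap} shows that $e\to0$
and $\chi\to0$ at fixed points. Then $s\to0$ by~\eqref{eq: dist}, and
$q\to p_0$. So there is a $\rho_1\in(0,\rho_2)$ such that
\[
\beta(q)<\beta(p_0)+\beta_1\quad
\text{at all fixed points with $\rho=\rho_1$ and $\Theta\in\cI$.}
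\]
Given $\Theta\in\cI$ and
$\beta^*\in[\beta(p_0)+\beta_1,\beta(p_0)+2\beta_1]$, let $\hat\rho$ be
the point of $[\rho_1,\rho_2]$ nearest to $\rho+\beta^*-\beta(q)$. Apply
Schauder's theorem to the map
$(\chi,e,s,\rho)\mapsto(\hat\chi,\hat e,\hat s,\hat\rho)$ on
$\cK\times[\rho_1,\rho_2]$. The last two inequalities exclude fixed
points with $\rho=\rho_1$ or $\rho=\rho_2$. We obtain a hexagon with
$\beta(q)=\beta^*$.

For every large $n$, there is an integer $m$ prime to~$n$ with
$\pi m/n\in\cI$. (By inclusion and exclusion, the number of such~$m$
differs from $|\cI|\,\varphi(n)/\pi$ by at most the number of divisors
of~$n$, where $\varphi$ is Euler's function.) Take $\Theta=\pi m/n$. When
$\pi/n<\beta_1$, we may also take $\beta^*\in\pi\bbZ/n$. The reflections
in the sides of the hexagon then generate a group~$\Gamma$ of order~$4n$,
the product of a dihedral group of order~$2n$ and the horizontal
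reflection.

Take one copy of the hexagon for each element of~$\Gamma$, and join the
copies along their sides according to the reflections. Four copies meet
at each vertex. This gives a closed connected immersed surface of
class~$C^2$. The unit normal is tangent to the mirrors along the sides,
so it extends equivariantly. The surface is therefore oriented and
satisfies $\cW=0$, and it is smooth by elliptic regularity. Its Euler
characteristic is $4n\,(1-\frac62+\frac64)=-2n$, so its genus is~$n+1$.
\end{proof}

\begin{remark}
Proposition~\ref{prop: onlytori} shows that uniform ellipticity cannot be
weakened to ellipticity in Theorem~\ref{thm: genus}. We do not know
whether the bounds on $f''$ and $f'''$ are needed, or whether every genus
occurs under~\eqref{eq: U}, as it does for constant mean curvature.
\end{remark}

\end{document}
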